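\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mr}{\mathbb R}
\newcommand{\mh}{\mathbb H}
\newcommand{\me}{\mathbb E}
\newcommand{\un}{\mathbf n}
\newcommand{\minor}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{mycoro}[mytheo]{Corollary}
\newtheorem{mylemma}[mytheo]{Lemma}
\numberwithin{equation}{section}
\begin{document}
\title[Additive twists of symmetric-square coefficients]{Additive twists of symmetric-square coefficients down to the square root of the conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Sums of Hecke eigenvalues against an additive character have a long history. For a fixed cusp form on $GL_2$ they exhibit square-root cancellation, whatever the character. For a fixed cusp form on $GL_3$, Miller \cite{Miller} obtained the exponent $3/4+\eps$ from the Voronoi formula of \cite{MS}. When the form varies, a more basic question comes first: how long must the sum be before one can save any power at all?

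We consider this question for symmetric squares. Let $u$ be a Hecke--Maass cusp form for $SL_2(\mz)$ with Laplace eigenvalue $1/4+r^2$ and Hecke eigenvalues $\lambda(n)$. Let $F$ be its symmetric-square lift and put $T=2r$. The Laplace eigenvalue $\lambda_F(\Delta)=1+T^2$ has the size of the analytic conductor of $F$. Write
\begin{equation}
A(n)=A_F(1,n)=\sum_{ml^2=n}\lambda(m^2),\qquad S_F(N,\alpha)=\sum_{n\le N}A(n)e(\alpha n).
\end{equation}
Xiaoqing Li and Young \cite{LY} proved that, uniformly in $F$ and $\alpha$,
\begin{equation}\label{eq:LY}
S_F(N,\alpha)\ll N^{3/4+\eps}\lambda_F(\Delta)^{D+\eps}
\end{equation}
with $D=1/3$, and with $D=1/4$ under the Ramanujan conjecture. Godber \cite{Godber} adapted their method to lifts of holomorphic forms. Xiannan Li \cite{Li} extended it to all tempered Maass forms for $SL_3(\mz)$, with exponent $5/12$ on the conductor, or $1/4$ under the Ramanujan conjecture.

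The bound \eqref{eq:LY} is nontrivial for $N>T^{8/3+\eps}$, and conditionally for $N>T^{2+\eps}$. For $\alpha=0$, on the other hand, the functional equation gives cancellation once $N>T^{1+\eps}$. Our main result reaches this range for every $\alpha$, with no unproved hypothesis.

\begin{mytheo}\label{thm:range}
For every $\delta>0$ there is an $\eta>0$ such that
\begin{equation}
S_F(N,\alpha)\ll_\delta N^{1-\eta}
\end{equation}
for all $F$ as above, all $\alpha\in\mr$ and all $N\ge T^{1+\delta}$.
\end{mytheo}

We also remove the Ramanujan conjecture from \eqref{eq:LY}.

\begin{mytheo}\label{thm:quarter}
The bound \eqref{eq:LY} holds unconditionally with $D=1/4$, with an implied constant depending only on $\eps$.
\end{mytheo}

Since $\lambda(n^2)=\sum_{d^2m=n}\mu(d)A(m)$, both theorems also hold with $\lambda(n^2)$ in place of $A(n)$.

The range in Theorem \ref{thm:range} is the whole range short of subconvexity. The same statement for $N\ge T^{1-\delta}$, even at $\alpha=0$, would give a subconvex bound for $L(F,1/2)$, as would any $D<1/8$ in \eqref{eq:LY}. The natural common strengthening of our two theorems is therefore $D=1/8$. We do not prove this. Theorem \ref{thm:range} has the range that $D=1/8$ would give, but our $\eta$ is very small.

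Theorem \ref{thm:quarter} comes from adding a positivity argument to the analysis in \cite{LY}. Theorem \ref{thm:range} needs a different method, and we use the Voronoi formula only on the major arcs. Let $\|\cdot\|$ denote the distance to the nearest integer, and put
\[
\minor(N,Q)=\{\alpha\in\mr:\ \|q\alpha\|>Q/N\text{ for all integers }1\le q\le Q\}.
\]
On these minor arcs we rely on the following estimate.

\begin{mytheo}\label{thm:RS}
For every $0<\delta<1$ there is an $\eta>0$ such that
\begin{equation}
\sum_{n\le N}\lambda(n)^2e(\alpha n)\ll_\delta NT^{-\eta}
\end{equation}
whenever $T^{1+\delta}\le N\le T^3$ and $\alpha\in\minor(N,T^\delta)$.
\end{mytheo}

A smooth version of this sum is the correlation of $u(z)$ and $u(z+\alpha)$ along a horocycle of length about $N/T$. Such pairs of horocycles were studied by Blomer and Michel \cite{BM} and by Burrin \cite{Burrin}. They fall under the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW}. Applied to $u\otimes u$, that theorem loses a fixed power of $T$, which is fatal when the length is $T^\delta$. We instead write the correlation as an average of matrix coefficients of $SL_2(\mr)$, and use \cite{LMW} only to describe the group elements that occur. Section \ref{section:matrix} shows that very coarse information on these elements forces cancellation at frequency $T$.

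In that section, passing to a high convolution power follows the strategy of Bourgain and Gamburd \cite{BG}. Commutators are a familiar way to reach fine scales, as in the Solovay--Kitaev argument and in \cite{Dolgopyat}. The shift of variables in Lemma \ref{lemma:Weyl} is modelled on the monotonicity of the bias of a multilinear form under restriction \cite{Lovett}.

\section{Prerequisites}
Implied constants may depend on fixed exponents such as $\eps,\delta,\kappa$, but never on $u$ or $\alpha$. An exponent written $O(1)$ is absolute. Let $\ell$ be the Liouville function. The Hecke relations give the convolution identity
\begin{equation}\label{eq:conv}
A=\ell*\lambda^2 .
\end{equation}
By Theorem 3.2 and Lemma 3.3 of \cite{LY},
\begin{equation}\label{eq:moments}
\sum_{n\le x}\big(A(n)^2+\lambda(n)^4\big)\ll x(xT)^\eps .
\end{equation}
In particular, the convexity bound for $L(F,s)$ holds uniformly in $F$.

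Let $w$ be smooth and supported on $[N,2N]$, with $w^{(j)}\ll_j N^{-j}$. Let $\alpha=a/q+\theta$ with $(a,q)=1$, $1\le q\le N$ and $|\theta|\le1$. Put
\begin{equation}\label{eq:Sdef}
S=\sum_nA(n)e(\alpha n)w(n),\qquad t=2\pi|\theta|N.
\end{equation}
We quote the outcome of the Voronoi formula, Weil's bound and stationary phase.

\begin{mytheo}[{\cite[(4.4) and Lemma 6.1]{LY}}]\label{thm:Voronoi}
We have
\begin{equation}\label{eq:Voronoi}
S\ll q^{3/2+\eps}\sum_\pm\sum_{n_1\mid q}\sum_{n_2\ge1}\frac{|A_F(n_2,n_1)|}{n_1^{3/2}n_2}\Big|\Psi_\pm\Big(\frac{n_2n_1^2}{q^3}\Big)\Big|,
\end{equation}
where the integral transforms $\Psi_\pm$ satisfy
\begin{equation}\label{eq:Psi}
\Psi_\pm(x)\ll (NT)^\eps M\Big(1+\frac{xN}{U(NT)^\eps}\Big)^{-1}+\frac{MV}{1+V|x/x_0-1|}.
\end{equation}
Here
\begin{gather*}
M=\max(T,t^{3/2}),\qquad U=(1+t)(T+t)^2,\\
V=\min(t,T^2/t^2),\qquad x_0=\frac{tT^2}{(2\pi)^3N},
\end{gather*}
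and the last term of \eqref{eq:Psi} is present only if $V\ge2$ and $|x/x_0-1|\le1/2$.
\end{mytheo}

That last term combines the three nonzero cases of the quantity $\mathcal E_\Delta$ in \cite{LY}. Where we have omitted it, $\mathcal E_\Delta$ is absorbed by the first term.

Next let $G=SL_2(\mr)$ and $\Gamma=SL_2(\mz)$, and write $|g|$ for the operator norm of a matrix. For a parameter $Y\ge1$ put
\[
\un(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad h_x=\un(x)\begin{pmatrix}Y^{-1/2}&0\\0&Y^{1/2}\end{pmatrix},
\]
so that $h_xz=x+z/Y$ for $z$ in the upper half-plane $\mh$.

\begin{mytheo}[{\cite[Theorem 1.1]{LMW}}]\label{thm:LMW}
There are absolute constants $B\ge1$ and $\kappa_0>0$, and a Sobolev norm $\mathcal S$, with the following property. If $R$ is sufficiently large, $Y\ge R^B$ and $\alpha\in[0,1]$, then at least one of these statements holds.
\begin{enumerate}
\item For all $\varphi\in C_c^\infty((\Gamma\backslash G)^2)$,
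\[
\Big|\int_0^1\varphi(h_x,h_{x+\alpha})\,dx-\int\varphi\Big|\le\mathcal S(\varphi)R^{-\kappa_0},
\]
the second integral being against the invariant probability measure.
\item Some point within distance $(R\log Y)^B/Y$ of $(\Gamma,\Gamma\un(\alpha))$ has a periodic orbit of volume at most $R$ under the diagonal action of $G$.
\end{enumerate}
\end{mytheo}

We have transposed the statement to right actions. The points $(\Gamma,\Gamma\un(\alpha))$ lie in a compact set, so the threshold for $R$ is absolute.

\section{Bounding $S$}
\subsection{Short intervals}
In \cite{LY} the Ramanujan conjecture serves to bound $|A(n)|$ on short intervals. The following substitute suffices.

\begin{mylemma}\label{lemma:short}
For $X\ge1/2$ and $2\le V\le T$,
\[
\sum_{|n-X|\le X/V}|A(n)|\ll(XT)^\eps\big(X/V+(XT)^{1/2}V^{1/4}\big).
\]
\end{mylemma}
\begin{proof}
Since $1*\ell$ is the indicator function of the squares, \eqref{eq:conv} gives
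\[
|A|\le 1*\lambda^2\le 1*1*A.
\]
The Dirichlet series of the right side is $\zeta(s)^2L(F,s)$. Choose a smooth nonnegative majorant $g$ of $[1-1/V,1+1/V]$ whose Mellin transform satisfies $\widetilde g(s)\ll_jV^{-1}(1+|s|/V)^{-j}$ in vertical strips. Our sum is at most
\[
\frac1{2\pi i}\int_{(2)}\zeta(s)^2L(F,s)\widetilde g(s)X^s\,ds.
\]
Move the contour to $\operatorname{Re}s=1/2$. By the convexity bound, the residue at $s=1$ is $\ll(XT)^\eps X/V$. On the new line use
\[
L(F,\tfrac12+i\tau)\ll\big((1+|\tau|)(T+|\tau|)^2\big)^{1/4+\eps}
\]
and the second moment of $\zeta$.
\end{proof}

\subsection{A general bound}
\begin{mylemma}\label{lemma:general}
With the notation \eqref{eq:Sdef},
\[
S\ll(NT)^\eps\Big(q^{3/2}(T+t^{3/2})+(NT)^{1/2}\min(t^{3/4},T^{1/2})\Big).
\]
\end{mylemma}
\begin{proof}
As in the proof of \cite[Lemma 4.1]{LY}, we have
\[
A_F(n_2,n_1)\ll\sum_{d\mid(n_1,n_2)}|A(n_2/d)|(n_1/d)^{1/2}.
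\]
Insert this in \eqref{eq:Voronoi}, and write $n_1=dm$, $n_2=dn$ and $k=d^3m^2$. The pair $d,m$ has weight $d^{-5/2}m^{-1}\le k^{-1/2}$, so
\[
S\ll q^{3/2+\eps}\max_\pm\max_{k\le q^3}k^{-1/2}\sum_n\frac{|A(n)|}n|\Psi_\pm(kn/q^3)|.
\]
By \eqref{eq:moments}, the first term of \eqref{eq:Psi} contributes $\ll(NT)^\eps q^{3/2}M$.

For the second term put $X=x_0q^3/k$. The sum is empty unless $X\ge1/2$. Split $|n/X-1|$ dyadically, and apply Lemma \ref{lemma:short} with the powers of $2$ in $[2,V]$ in place of $V$. Up to a factor $(NT)^\eps$, the contribution is
\[
\ll \frac{q^{3/2}M}{k^{1/2}}\Big(1+\frac{T^{1/2}V^{5/4}}{X^{1/2}}\Big)\ll q^{3/2}M+(NT)^{1/2}V^{5/4}\frac{M}{t^{1/2}T}.
\]
Finally, $M/(t^{1/2}T)=V^{-1/2}$ and $V\le\min(t,T^{2/3})$.
\end{proof}

\subsection{Uniform bound}
We prove Theorem \ref{thm:quarter}. Suppose $N\ge T^2$ and put $Q=N^{1/2}T^{-1/3}$. By Dirichlet's theorem we may take $q\le Q$ and $qt\le2\pi N/Q$. Lemma \ref{lemma:general} then gives
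\[
S\ll N^\eps\big(Q^{3/2}T+(N/Q)^{3/2}+N^{1/2}T\big)\ll N^{3/4+\eps}T^{1/2}.
\]
For $N<T^2$ the bound $S\ll N^{3/4}T^{1/2+\eps}$ follows from \eqref{eq:moments}. These bounds are uniform in $\alpha$, so the weight can be removed at the cost of a logarithm, exactly as in \cite[Section 9]{LY}. \qed

\section{Initial steps towards Theorem \ref{thm:range}}
Here we deduce Theorem \ref{thm:range} from Theorem \ref{thm:RS}. For $N>T^3$, Theorem \ref{thm:quarter} gives the bound $N^{11/12+\eps}$. So from now on we assume that $0<\delta<1$, that $T^{1+\delta}\le N\le T^3$, and that $T$ is large. Put $Q=T^{\delta/10}$.

\subsection{Major arcs}
Suppose $\alpha\notin\minor(N,Q)$. Then $|\alpha-a/q|\le Q/N$ for a reduced fraction with $q\le Q$. Let $N/Q\le N'\le N$ and $|\beta|\le Q$. A smooth sum of length $\asymp N'$ at the point $\alpha+\beta/N'$ has $t\ll Q$. By Lemma \ref{lemma:general} it is
\[
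\ll Q^3(NT)^{1/2+\eps}\ll N^{1+\eps}Q^{-2}.
\]
Apply Lemma \ref{lemma:unsmoothing} below with $Z=Q^{1/2}$, taking for $W$ a fixed bump function equal to $1$ on $[1,2]$. It bounds the sharp sum over $N'<n\le2N'$ by $N^{1+\eps}Q^{-1/4}$. Summing dyadically, and using \eqref{eq:moments} for $n\le2N/Q$, we get $S_F(N,\alpha)\ll N^{1+\eps}Q^{-1/4}$.

\subsection{Minor arcs}
Suppose $\beta\in\minor(x,P)$ with $P\ge1$. Directly from the definition,
\begin{equation}\label{eq:dilate}
d\beta\in\minor(x/d,P^{1/2})\qquad(1\le d\le P^{1/2}).
\end{equation}
By Dirichlet's theorem, $|\beta-a/q|\le q^{-2}$ for a reduced fraction with $P<q\le x/P$. The Vinogradov--Davenport bound \cite[Theorem 13.9]{IK} gives
\[
\sum_{n\le x}\mu(n)e(\beta n)\ll x^{1/2+\eps}\big(xq^{-1/2}+x^{4/5}+(xq)^{1/2}\big)^{1/2}\ll x^{1+\eps}P^{-1/5}.
\]
Write $\ell(n)=\sum_{k^2m=n}\mu(m)$, use \eqref{eq:dilate} for $k\le P^{1/4}$, and estimate the other $k$ trivially. This gives
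\begin{equation}\label{eq:Liouville}
\sum_{n\le x}\ell(n)e(\beta n)\ll x^{1+\eps}P^{-1/10}.
\end{equation}

Now let $\alpha\in\minor(N,Q)$. By \eqref{eq:conv},
\[
S_F(N,\alpha)=\sum_{dm\le N}\ell(d)\lambda(m)^2e(\alpha dm).
\]
For $d\le Q^{1/2}$, \eqref{eq:dilate} lets us apply Theorem \ref{thm:RS}, with $\delta/20$, to the sum over $m$. These terms give $\ll NT^{-\eta}\log T$. For $m\le Q^{1/2}$ we apply \eqref{eq:dilate} and \eqref{eq:Liouville} to the sum over $d$, and get $\ll N^{1+\eps}Q^{-1/20}$. The overlap of the two ranges is $\ll QN^\eps$.

Divide the remaining terms into dyadic ranges $d\asymp D_1$, $m\asymp M_1$, with $D_1,M_1\ll NQ^{-1/2}$. Choose $a/q$ as above, with $Q<q\le N/Q$. By Cauchy--Schwarz in $d$, the square of each piece is
\begin{align*}
&\ll D_1\sum_{m\asymp M_1}\lambda(m)^4\sum_{|h|\ll M_1}\min(D_1,\|h\alpha\|^{-1})\\
&\ll N^{1+\eps}(N/q+D_1+M_1+q)\ll N^{2+\eps}Q^{-1/2}.
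\end{align*}
This completes the deduction.

\section{Bounds on matrix coefficients}\label{section:matrix}
This section makes no use of automorphic forms. Call a vector $f$ in a unitary representation $\pi$ of $G$ \emph{regular} if $\|f\|\le1$ and
\begin{equation}\label{eq:regular}
\|\pi(g)f-f\|\le T|g-1|\quad(g\in G),\qquad\int_\mr|\langle\pi(\un(x))f,f\rangle|^2dx\le\frac1T.
\end{equation}
Let $\mathcal F$ be the class of functions $\phi(g)=|\langle\pi(g)f,f'\rangle|$ with $f$ regular and $\|f'\|\le1$. It is closed under left translation, and its members satisfy
\begin{equation}\label{eq:Lip}
0\le\phi\le1,\qquad|\phi(gh)-\phi(g)|\le T|h-1|.
\end{equation}
All estimates below are uniform over $\mathcal F$.

To $\phi$ we attach $\psi(g)=|\langle\pi(g)f,f\rangle|$, which also lies in $\mathcal F$. If $k$ is even and $g,g_1,\dots,g_k$ are independent and identically distributed, then
\begin{equation}\label{eq:power}
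\big(\me\,\phi(g)\big)^k\le\me\,\psi(g_1^{-1}g_2\cdots g_{k-1}^{-1}g_k).
\end{equation}
Indeed, $\me\,\phi(g)=\langle Uf,f'\rangle$ with $U=\me\,z(g)\pi(g)$ for suitable $|z(g)|=1$. By the spectral theorem and H\"older's inequality, $\|Uf\|^k\le\langle(U^*U)^{k/2}f,f\rangle$.

\begin{mylemma}\label{lemma:AP}
For $\phi\in\mathcal F$, $P\ge1$ and $\beta\ne0$,
\[
\frac1P\sum_{|j|\le P}\phi(\un(j\beta))\ll P^{-1/6}+(P|\beta|T)^{-1/4}.
\]
\end{mylemma}
\begin{proof}
By \eqref{eq:power} with $k=2$ and Cauchy--Schwarz, the fourth power of the left side is $\ll P^{-1}\sum_{|j|\le2P}\psi(\un(j\beta))^2$. For $\tau>0$, \eqref{eq:Lip} gives
\[
\psi(\un(y))^2\ll\frac1\tau\int_y^{y+\tau}\psi(\un(x))^2dx+(T\tau)^2.
\]
Each $x$ lies in at most $1+\tau/|\beta|$ intervals $[j\beta,j\beta+\tau]$. By \eqref{eq:regular}, the fourth power is thus $\ll(PT\tau)^{-1}+(P|\beta|T)^{-1}+(T\tau)^2$. Take $T\tau=P^{-1/3}$.
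\end{proof}

\subsection{A Weyl inequality for matrix products}
For a positive integer $J$, let $\mathcal B_J$ be the set of integral $2\times2$ matrices of trace zero with entries in $[-J,J]$. Put
\[
E=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad H=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]

\begin{mylemma}\label{lemma:Weyl}
Fix $s\ge2$ and $m\ge1$, and put $k=m(3\cdot2^{s-1}-2)$. Suppose $0<\rho=J|\theta|\le1$. Let $X_1,\dots,X_k$ be independent and uniform on $\mathcal B_J$, and let $g_i=1+\theta X_i+O(\rho^2)$ be a real matrix depending only on $X_i$. Let $\xi$ be a real linear form on $2\times2$ matrices. Put $\zeta=2^{s-1}\theta^s\xi(E)$, and suppose $|\zeta-a/q|\le q^{-2}$ with $(a,q)=1$. Then
\[
\me\,e\big(\xi(g_1\cdots g_k)\big)\ll(1+\rho^{s+1}|\xi|)^{8k}\Big((Jq)^\eps\Big(\frac1q+\frac1J+\frac q{J^s}\Big)\Big)^{m/2^s}.
\]
\end{mylemma}
\begin{proof}
The iterated group commutator $[x_1,[x_2,\dots,[x_{s-1},x_s]\dots]]$, where $[x,y]=xyx^{-1}y^{-1}$, is a word of length $3\cdot2^{s-1}-2$. Write it down $m$ times in a row. Say that position $i\le k$ lies in the $l(i)$-th copy and carries the letter $x_{c(i)}^{\sigma(i)}$, with $\sigma(i)=\pm1$. We call $c(i)$ the colour of $i$. For $\mathbf X=(X_1,\dots,X_k)$ define
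\[
\Lambda(\mathbf X)=\sum X_{i_1}\cdots X_{i_s},
\]
the sum being over $i_1<\dots<i_s$ of distinct colours. This is linear in the variables of each colour.

For $y=(y_{lj})\in\mz^{m\times s}$, let $\iota(y)$ be the $k$-tuple whose $i$-th entry is $\sigma(i)y_{l(i)c(i)}H$ if $c(i)<s$, and $\sigma(i)y_{l(i)s}E$ if $c(i)=s$. We claim that
\begin{equation}\label{eq:comm}
\Lambda(\iota(y))=2^{s-1}\sum_{l\le m}y_{l1}\cdots y_{ls}\,E.
\end{equation}
Adjoin central variables $z_1,\dots,z_s$ with $z_j^2=0$. Then $\Lambda(\mathbf X)$ is the coefficient of $z_1\cdots z_s$ in $\prod_i(1+z_{c(i)}X_i)$. For nonconstant monomials $z,z'$ in these variables we have $(1+zX)^{-1}=1-zX$ and
\[
[1+zX,1+z'X']=1+zz'(XX'-X'X).
\]
Since $HE-EH=2E$, the $l$-th copy of the word evaluates at $\iota(y)$ to $1+z_1\cdots z_s2^{s-1}y_{l1}\cdots y_{ls}E$. This proves \eqref{eq:comm}.

Now write $g_i=1+\theta X_i+\rho^2R_i$ and expand $\xi(g_1\cdots g_k)$. The terms involving all $s$ colours add up to
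\[
\theta^s\xi(\Lambda(\mathbf X))+\rho^{s+1}|\xi|\mathcal P,
\]
where $\mathcal P$ is a polynomial of bounded degree and with bounded coefficients in the $7k$ bounded coordinates of the $X_i/J$ and the $R_i$. Multiply $e(\rho^{s+1}|\xi|\mathcal P)$ by a fixed smooth cutoff in these coordinates. Integrating by parts $8k$ times shows that its Fourier transform has $L^1$ norm $\ll(1+\rho^{s+1}|\xi|)^{8k}$. At this cost we may replace it by a product of unimodular functions of the individual $X_i$. As $s\ge2$, it remains to bound
\[
\Sigma=|\mathcal B_J|^{-k}\sum_{\mathbf X}e\big(\theta^s\xi(\Lambda(\mathbf X))\big)\prod_{j\le s}F_j(\mathbf X),
\]
where $|F_j|\le1$ and $F_j$ does not involve the variables of colour $j$. Extending the $F_j$ by zero, we may let each $X_i$ run over all integral matrices of trace zero.

Replace $\mathbf X$ by $\mathbf X+\iota(y)$ and average over $y\in\{1,\dots,J\}^{m\times s}$. Only $\mathbf X\in\mathcal B_{2J}^k$ contribute. For fixed $\mathbf X$, the difference $\Lambda(\mathbf X+\iota(y))-\Lambda(\iota(y))$ is a sum of terms each of which omits some column of $y$. By \eqref{eq:comm},
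\[
\Sigma\ll\Big|\me_y\,e\Big(\zeta\sum_{l\le m}y_{l1}\cdots y_{ls}\Big)\prod_{j\le s}G_j(y)\Big|
\]
for some $|G_j|\le1$, where $G_j$ does not involve the $j$-th column. Applying Cauchy--Schwarz once for each column removes the $G_j$, and the resulting average factors over $l$. Thus $|\Sigma|^{2^s}\ll b^m$, where
\[
b=\me\,e\Big(\zeta\prod_{j\le s}(y_j-y_j')\Big)\ll J^{-s}\sum_{|h_1|,\dots,|h_{s-1}|<J}\min\big(J,\|\zeta h_1\cdots h_{s-1}\|^{-1}\big)
\]
and the $y_j,y_j'$ are independent and uniform on $\{1,\dots,J\}$. As in the proof of Weyl's inequality \cite[Lemma 2.4]{Vaughan}, the divisor bound gives $b\ll(Jq)^\eps(q^{-1}+J^{-1}+qJ^{-s})$.
\end{proof}

\subsection{Averages over a box}
\begin{mytheo}\label{thm:box}
For every $0<\kappa<1/2$ there is an $\eta>0$ with the following property. Suppose that
\[
T^\kappa\le J\le T^5,\qquad T^{\kappa-1}\le\rho=J|\theta|\le T^{-\kappa},
\]
and that $g_X\in G$ satisfies $g_X=1+\theta X+O(\rho^2)$ for each $X\in\mathcal B_J$. Then for all $\phi\in\mathcal F$,
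\[
J^{-3}\sum_{X\in\mathcal B_J}\phi(g_X)\ll T^{-\eta}.
\]
\end{mytheo}
\begin{proof}
Put $c_1=\kappa$ and $c_{s+1}=4^{-s-6}c_s$. Let $s\ge1$ be minimal with $T\rho^{s+1}\le T^{c_{s+1}}$. Then $T\rho^s\ge T^{c_s}$, and so $s\le1/\kappa$. Write $c=c_{s+1}$.

Suppose first that $s=1$. Write $X=X_0+jE$, where $X_0$ is lower triangular, and fix $X_0$. The elements $g_X\un(-j\theta)=1+\theta X_0+O(\rho^2)$ lie in a ball in $G$ of radius $O(T^{c-1})$. Cover it by $O(T^{6c})$ balls of radius $T^{-1-c}$, with centres $h$. By \eqref{eq:Lip},
\[
\phi(g_X)\le\sum_h\phi(h\un(j\theta))+O(T^{-c}).
\]
By Lemma \ref{lemma:AP}, the average over $j$ is $\ll T^{6c-\kappa/6}+T^{-c}\ll T^{-c}$.

Now let $s\ge2$, and put
\[
Q=T^{c_s/20},\qquad P=J^s/Q,\qquad\beta=2^{s-1}\theta^s,\qquad\Xi=T^{1+c}.
\]
Both $P$ and $P|\beta|T$ are at least $Q^{19}$. Let $m$ be large in terms of $\kappa$, and let $k$ be as in Lemma \ref{lemma:Weyl}; it is even. By \eqref{eq:power} it suffices to prove
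\begin{equation}\label{eq:goal}
\me\,\psi(g)\ll T^{-c},\qquad g=g_{X_1}^{-1}g_{X_2}\cdots g_{X_{k-1}}^{-1}g_{X_k}.
\end{equation}
Since $g_{-X}^{-1}=1+\theta X+O(\rho^2)$, Lemma \ref{lemma:Weyl} applies to $g$.

We use the coordinates $p(g)=(g_{12},g_{11}-1,g_{21})$ on the part of $G$ where $g_{11}\ne0$. With $\mathbf e=(1,0,0)$, they satisfy
\begin{equation}\label{eq:line}
p^{-1}(x+y\mathbf e)=p^{-1}(x)\,\un\big(y/(1+x_2)\big).
\end{equation}
Put $\psi_0(x)=\psi(p^{-1}(x))$ for $|x|\le1/2$, and $\psi_0(x)=0$ otherwise. Fix a Schwartz probability density $\varphi$ on $\mr^3$ whose Fourier transform is supported in the unit ball. Let $\nu$ be the probability density obtained by convolving the law of $p(g)$ with $\Xi^3\varphi(\Xi x)$. As $p(g)\ll\rho$, \eqref{eq:Lip} gives
\begin{equation}\label{eq:smoothed}
\me\,\psi(g)=\int\psi_0(x)\nu(x)\,dx+O(T^{-c}).
\end{equation}

Fix a smooth $0\le\chi\le1$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Define
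\[
\mathcal M(\zeta)=\sum_{q\le Q}\ \sum_{\substack{a\in\mz\\(a,q)=1}}\chi\big(P(\zeta-a/q)\big)=\sum_{j\in\mz}\mathcal M_je(-j\zeta).
\]
The summands in the middle have disjoint supports, and Poisson summation gives $\mathcal M_j\ll Q^2P^{-1}(1+|j|/P)^{-2}$. If $\mathcal M(\zeta)\ne1$, then Dirichlet's theorem gives a reduced fraction with $|\zeta-a/q|\le1/(qP)$ and $Q<q\le P$.

Now $\widehat\nu(\xi)$ vanishes unless $|\xi|\le\Xi$, and then $\rho^{s+1}|\xi|\le T^{2c}$. So if $\mathcal M(\beta\xi_1)\ne1$, Lemma \ref{lemma:Weyl} gives
\[
\widehat\nu(\xi)\ll T^{16ck}Q^{-m/2^{s+1}}\le Q^{-m/2^{s+2}}\le T^{-7}.
\]
The second inequality uses $16ck\le2^{-s-7}c_sm$, and the third fixes our choice of $m$. By Fourier inversion,
\[
\nu(x)=\sum_j\mathcal M_j\,\nu(x-j\beta\mathbf e)+O(T^{-1}),
\]
and therefore
\[
\int\psi_0(x)\nu(x)\,dx\le\sup_x\sum_j|\mathcal M_j|\,\psi_0(x+j\beta\mathbf e)+O(T^{-1}).
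\]
The sum vanishes unless $|x_2|\le1/2$. Split it into blocks of about $P$ consecutive $j$, and apply \eqref{eq:line} and Lemma \ref{lemma:AP} to a left translate of $\psi$ on each block. The sum is $\ll Q^{2-19/6}\le Q^{-1}\le T^{-c}$. With \eqref{eq:smoothed} this proves \eqref{eq:goal}.
\end{proof}

\subsection{Two consequences}
These correspond to the two alternatives of Theorem \ref{thm:LMW}. In both, $0<\kappa<1$ and $\eta>0$ depends only on $\kappa$.

\begin{mycoro}\label{coro:flat}
Let $\tau=T^{-\kappa}$ and $K\ge2$. Let $\nu$ be a measure on $\{g\in G:|g|\le K\}$ such that $\nu\{g:|g-g_0|\le\tau\}\le K\tau^3$ for all $g_0\in G$. Then $\int\phi\,d\nu\ll K^{O(1)}T^{-\eta}$ for $\phi\in\mathcal F$.
\end{mycoro}
\begin{proof}
Take $J=\lceil\tau^{-1/2}\rceil$ and $\theta=J^{-2}$, so that $\rho=1/J$ and $\theta=\rho^2$. Let $\mathcal C$ be the set of real matrices of trace zero with entries in $[-1,1]$. The support of $\nu$ is covered by $K^{O(1)}J^3$ sets $g_0\exp(\rho\,\mathcal C)$ with $|g_0|\le K$. Each of these is covered by the cells $g_0\exp(\theta X+\theta\mathcal C)$ with $X\in\mathcal B_J$, and each cell has measure $\ll K^{O(1)}J^{-6}$. Let $g_0g_X$ maximize $\phi$ on the cell. Then $g_X=1+\theta X+O(\rho^2)$, and Theorem \ref{thm:box} applies to $\phi(g_0\,\cdot)$ with $\kappa/4$ in place of $\kappa$.
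\end{proof}

For $v=(c,d)\in\mz^2$ put
\[
X_v=\begin{pmatrix}cd&d^2\\-c^2&-cd\end{pmatrix}.
\]
This matrix is nilpotent. It equals $\gamma^{-1}E\gamma$ when $\gamma\in\Gamma$ has bottom row $v$.

\begin{mycoro}\label{coro:cone}
Let $V$ be an integer with $T^\kappa\le V\le T^2$, and suppose $\varrho=V^2|\theta|\ge T^{\kappa-1}$. If $v$ is uniform on $\mz^2\cap[-V,V]^2$, then for $\phi\in\mathcal F$,
\[
\me\,\phi(1+\theta X_v)\ll(1+\varrho)^{O(1)}T^{-\eta}.
\]
\end{mycoro}
\begin{proof}
Call the left side $\sigma$, and put $g_v=1+\theta X_v$. We first prove
\begin{equation}\label{eq:middle}
\sigma\ll(\varrho+\varrho^{-1})^{C}T^{-\eta_1}
\end{equation}
with $C\ge1$ absolute and $\eta_1=\eta_1(\kappa)>0$.

By \eqref{eq:power}, $\sigma^2\le\me\,\psi(g_v^{-1}g_{v'})$. Let $K\ge\varrho+\varrho^{-1}$ be large. Discard the pairs with $|\det(v,v')|\le V^2/K$, which have probability $\ll K^{-1/2}+V^{-1}$. We claim that the remaining part of the law of $g_v^{-1}g_{v'}$ satisfies the hypotheses of Corollary \ref{coro:flat}, with $K^{O(1)}$ in place of $K$. We may assume $\tau\le K^{-20}$, as the claim is otherwise trivial.

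Fix $g\in G$, and suppose $|g_v^{-1}g_{v'}-g|\le\tau$ for a remaining pair. Then $|g|\ll K^2$ and
\begin{equation}\label{eq:vv}
g_{v'}=g_vg+O(K\tau).
\end{equation}
From $\tr(g_v^{-1}g_{v'})=2+\theta^2\det(v,v')^2$ we get $\tr g-2\gg K^{-4}$. Taking traces in \eqref{eq:vv}, we find
\[
\mathcal Q(v):=\frac{\theta\tr(X_vg)}{2-\tr g}=1+O(K^5\tau).
\]
The quadratic form $\mathcal Q$ has coefficients $\ll K^7V^{-2}$, and $\tau\ge1/V$. Hence $\mathcal Q=1+O(K^7\tau)$ on the unit square centred at $v$. Computing the area in polar coordinates, we see that there are $\ll K^7\tau V^2$ possible $v$. Given $v$, \eqref{eq:vv} determines $X_{v'}$ up to $O(K^2\tau V^2)$. As $|v'|\gg V/K$, it determines $\pm v'$ up to $O(K^3\tau V)$. So there are $\ll K^{13}\tau^3V^4$ pairs, which proves the claim.

Corollary \ref{coro:flat} now gives $\sigma^2\ll K^{-1/2}+V^{-1}+K^{O(1)}T^{-\eta}$. Taking $K$ to be $\varrho+\varrho^{-1}$ times a small power of $T$ proves \eqref{eq:middle}.

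It remains to treat $\varrho\le T^{-\eta_1/(2C)}$. Apply \eqref{eq:power} with $k=14$, and put $J=14V^2$. We have
\[
g_{v_1}^{-1}g_{v_2}\cdots g_{v_{13}}^{-1}g_{v_{14}}=1+\theta X+O(\varrho^2),\qquad X=\sum_i(-1)^iX_{v_i}\in\mathcal B_J.
\]
Let $P(X)$ be the probability of the value $X$. Then $(2V+1)^{56}\sum_XP(X)^2$ counts the $\mathbf c,\mathbf d\in\mz^{28}\cap[-V,V]^{28}$ with
\[
\sum_i(-1)^ic_i^2=\sum_i(-1)^ic_id_i=\sum_i(-1)^id_i^2=0.
\]
By Birch's theorem \cite[Theorem 1]{Birch}, $R$ integral quadratic forms in $n$ variables have $O(V^{n-2R})$ common integral zeros of size at most $V$, provided the locus where their Jacobian has rank less than $R$ has codimension greater than $2R(R+1)$. Here $\mathbf c$ and $\mathbf d$ are linearly dependent on that locus, so its codimension is at least $27>24$. Thus $\sum_XP(X)^2\ll J^{-3}$.

Among the products with a given $X$, let $g_X$ be one that maximizes $\psi$. If there is none, let $g_X=\exp(\theta X)$. By Cauchy--Schwarz,
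\[
\sigma^{14}\le\sum_XP(X)\psi(g_X)\ll\Big(J^{-3}\sum_X\psi(g_X)\Big)^{1/2}.
\]
Theorem \ref{thm:box}, with $\min(\kappa/2,\eta_1/(3C))$ in place of $\kappa$, completes the proof.
\end{proof}

\section{A horocycle integral}
Write $dz$ for the hyperbolic measure, and take $u$ real-valued with $L^2$ norm $1$ on $\Gamma\backslash\mh$. Then $u(x+iy)=\sum_{n\ne0}c_n(y)e(nx)$, with
\[
|c_n(y)|^2=\varkappa\cosh(\pi r)\lambda(|n|)^2\,yK_{ir}(2\pi|n|y)^2.
\]
By \cite{HL} and \cite{Iwaniec90}, $T^{-\eps}\ll\varkappa\ll T^\eps$. Fix a smooth, compactly supported function $\omega(x+iy)=\omega_1(x)\omega_2(y)$ on $\mh$, with $\omega_1,\omega_2\ge0$, $\int\omega_1=1$, and $\omega_2=1$ on $[1,2]$. Take $Y=8\pi N/r$ in the definition of $h_x$, and put
\[
I(\alpha)=\int_0^1\int_\mh u(h_{x+\alpha}z)u(h_xz)\omega(z)\,dz\,dx.
\]
Integrating over $x$ first gives
\begin{equation}\label{eq:unfold}
I(\alpha)=\frac{\varkappa}{8\pi N}\sum_{n\ne0}\lambda(|n|)^2W(|n|/N)e(\alpha n),
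\end{equation}
where
\[
W(v)=r\cosh(\pi r)\int_0^\infty K_{ir}(rvy/4)^2\omega_2(y)\frac{dy}y.
\]

\begin{mylemma}\label{lemma:W}
For fixed $j\ge0$ and $\sigma>0$ we have $v^jW^{(j)}(v)\ll v^{-\sigma}$. For large $T$ we have $W\gg1$ on $[1,2]$. Moreover, $m_n(y_0)=\int_{y_0}^\infty|c_n(y)|^2y^{-2}dy$ satisfies
\begin{equation}\label{eq:mass}
\sum_nm_n(y_0)\ll\frac{T^\eps}{y_0}\quad(y_0\ge1),\qquad\sum_nm_n(y_0)^2\ll\frac{T^{\eps}}{Ty_0^2}\quad(y_0\le1).
\end{equation}
\end{mylemma}
\begin{proof}
The Mellin transform of $K_{ir}^2$ gives
\[
W(v)=\frac1{2\pi i}\int_{(\sigma)}\gamma_r(s)\frac{\sqrt\pi\,\Gamma(s/2)}{4\Gamma((s+1)/2)}\widetilde\omega_2(-s)(v/4)^{-s}ds,
\]
where $\gamma_r(s)=r^{1-s}\cosh(\pi r)\Gamma(s/2+ir)\Gamma(s/2-ir)$. By Stirling's formula, $\gamma_r(s)$ grows at most polynomially on the line, uniformly in $r$, and tends to $\pi$ as $r\to\infty$. The first claim follows. It also follows that, uniformly on $[1,2]$,
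\[
W(v)\longrightarrow\frac\pi2\int_0^{4/v}\frac{\omega_2(y)}{\sqrt{1-(vy/4)^2}}\frac{dy}y\gg1.
\]
Summing the first claim over dyadic ranges of $y$ gives
\[
m_n(y_0)\ll T^{\eps-1}\lambda(|n|)^2(|n|y_0/T)^{-\sigma}.
\]
Now \eqref{eq:mass} follows from \eqref{eq:moments}, on taking $\sigma=1+\eps$ and $\sigma=1/2+\eps$.
\end{proof}

Let $K$ be a fixed positive power of $T$. For $b,g\in G$ define
\[
f_b(z)=u(z)\omega(b^{-1}z),\qquad\Phi_b(g)=\int_\mh u(gz)f_b(z)\,dz.
\]
The function $\Phi_b$ is left $\Gamma$-invariant. We shall use the fact that a ball of radius $O(\log K)$ about $i$ covers each point of $\Gamma\backslash\mh$ at most $K^{O(1)}$ times. On such a ball, $u$ and $T^{-1}\nabla u$ therefore have $L^2$ norm $\ll K^{O(1)}$.

\begin{mylemma}\label{lemma:regular}
If $|b|\le K$, there is a $\phi\in\mathcal F$ such that $|\Phi_b(g)|\le K^{O(1)}\phi(g)$ for all $|g|\le K^{10}$.
\end{mylemma}
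\begin{proof}
Let $\pi(g)f(z)=f(g^{-1}z)$ on $L^2(\mh)$. For $|g|\le K^{10}$ we have $\Phi_b(g)=\langle\pi(g)f_b,f'\rangle$, where $f'$ is $u$ cut off to a ball of radius $O(\log K)$ about $i$. So it suffices to show that $K^{-C}f_b$ is regular for some absolute $C$.

A unit element of the Lie algebra induces a vector field of length $\ll K^{O(1)}$ on the support of $f_b$, and $\|\nabla f_b\|\ll K^{O(1)}T$. This gives the first condition in \eqref{eq:regular}.

For the second, let $\widehat f_b(\xi,y)$ be the Fourier transform of $f_b(x+iy)$ in $x$. It vanishes for $y<y_0=K^{-3}$, and
\[
\widehat f_b(\xi,y)\ll K^{O(1)}\sum_n|c_n(y)|(1+|\xi-n|)^{-2}.
\]
The function $\langle\pi(\un(x))f_b,f_b\rangle$ is the Fourier transform of
\[
\int_0^\infty|\widehat f_b(\xi,y)|^2\frac{dy}{y^2}\ll K^{O(1)}\sum_nm_n(y_0)(1+|\xi-n|)^{-2}.
\]
By Plancherel and \eqref{eq:mass}, its squared $L^2$ norm is
\[
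\ll K^{O(1)}\sum_nm_n(y_0)^2\ll K^{O(1)}/T.\qedhere
\]
\end{proof}

Write $h_x=\gamma_xb_x$, measurably in $x$, with $\gamma_x\in\Gamma$ and $b_xi$ in the standard fundamental domain. Let $\mathcal G$ be the set of $x\in[0,1]$ with $|b_x|\le K$ and $|b_{x+\alpha}|\le K$. Note that
\begin{equation}\label{eq:coset}
\Gamma\un(\alpha)\gamma_x=\Gamma b_{x+\alpha}b_x^{-1}.
\end{equation}

\begin{mylemma}\label{lemma:local}
We have
\[
I(\alpha)\ll K^{-1/2}+K^{O(1)}\sup_{|b|\le K}\int_{\mathcal G}|\Phi_b(\un(\alpha)\gamma_x)|\,dx.
\]
\end{mylemma}
\begin{proof}
A point of $\Gamma\backslash\mh$ has $O(Y)$ preimages modulo integer translation with imaginary part $\gg1/Y$ \cite[Lemma 2.10]{IwaniecSpectral}. So for every $\Gamma$-invariant $\varphi\ge0$,
\[
\int_0^1\int_\mh\varphi(h_xz)\omega(z)\,dz\,dx=\frac1Y\int_{\mz\backslash\mh}\varphi(z)\omega_2(Y\operatorname{Im}z)\,dz\ll\int_{\Gamma\backslash\mh}\varphi(z)\,dz.
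\]
If $|b_x|>K$ and $\omega(z)\ne0$, then $h_xz$ projects to the part of the cusp of height $\gg K^2$. By \eqref{eq:mass}, $u^2$ has mass $\ll T^\eps K^{-2}$ there. By Cauchy--Schwarz, the $x\notin\mathcal G$ contribute $\ll T^\eps K^{-1}\ll K^{-1/2}$ to $I(\alpha)$.

For $x\in\mathcal G$, the inner integral in $I(\alpha)$ equals $\Phi_{b_x}(\un(\alpha)\gamma_x)$. For $|g|\le K^2$ and $|b|\le K$, the function $\Phi_b(g)$ is Lipschitz in $b$ with constant $K^{O(1)}$, because $b$ occurs only in $\omega$. By \eqref{eq:coset} we may therefore replace $b_x$ by the nearest of $K^{O(1)}$ fixed elements, with error $O(K^{-1})$.
\end{proof}

\section{Bounding $I(\alpha)$}
We can now prove the smooth form of Theorem \ref{thm:RS}.

\begin{mytheo}\label{thm:smooth}
Under the hypotheses of Theorem \ref{thm:RS}, $I(\alpha)\ll T^{-\eta}$ for some $\eta=\eta(\delta)>0$.
\end{mytheo}

We may take $\alpha\in[0,1]$. Note that $T^\delta\le N/T\le Y\ll T^2$. Apply Theorem \ref{thm:LMW} with $R=T^{\kappa_1}$, where $0<\kappa_1\le\delta/(10B)$. We treat its second alternative first, since that determines $\kappa_1$.

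\subsection{Near a periodic orbit}
Put $\epsilon_0=(R\log Y)^B/Y$. The point provided by alternative (2) is $(\Gamma g_1,\Gamma g_2)$, with $g_1=1+O(\epsilon_0)$ and $g_2=\un(\alpha)+O(\epsilon_0)$. Its orbit is periodic, so $g_2g_1^{-1}$ commensurates $\Gamma$. Thus $g_2g_1^{-1}=m^{-1/2}M$ for a primitive integral matrix $M$ of determinant $m$. The volume of the orbit is $\gg[\Gamma:\Gamma\cap M^{-1}\Gamma M]\ge m$, so $m\ll R$.

Now $M=m^{1/2}\un(\alpha)+O(m^{1/2}\epsilon_0)$, and the error tends to zero as $T\to\infty$. Hence $M$ is upper triangular, with equal diagonal entries $q=m^{1/2}$. We conclude that, for some integer $a$,
\begin{equation}\label{eq:theta}
\alpha=\frac aq+\theta,\qquad q\le R,\qquad T^{\delta/2-1}\le Y|\theta|\le R^{2B}.
\end{equation}
The lower bound comes from $q|\theta|\ge\|q\alpha\|>T^\delta/N$.

Take $K=R^{2B}$ and $V=\lceil KY^{1/2}\rceil$. For $x\in\mathcal G$, the bottom row $v$ of $\gamma_x=h_xb_x^{-1}$ has $|v|\le V$. It determines $\gamma_xi=x+O(K^2/Y)$ modulo $1$. So each $v$ arises from a set of $x$ of measure $\ll K^2/Y\ll K^4/V^2$. Also
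\[
\un(\alpha)\gamma_x=\un(a/q)\gamma_x\,(1+\theta X_v).
\]
The matrix $q\,\un(a/q)\gamma_x$ is integral of determinant $q^2$. By the Hermite normal form, $\un(a/q)\gamma_x\in\Gamma\sigma$ for one of at most $q^4$ matrices $\sigma\in G$, each with $|\sigma|\ll q$. By \eqref{eq:theta}, $T^{\delta/2-1}\le V^2|\theta|\ll K^3$. In particular $|\sigma(1+\theta X_v)|\le K^{10}$.

Lemmas \ref{lemma:regular} and \ref{lemma:local}, followed by Corollary \ref{coro:cone} with $\kappa=\delta/2$, give
\[
I(\alpha)\ll K^{-1/2}+K^{O(1)}\sup_{\phi\in\mathcal F}\me\,\phi(1+\theta X_v)\ll K^{-1/2}+K^{O(1)}T^{-\eta}.
\]
Here $\eta$ depends on $\delta$ but not on $\kappa_1$. We fix $\kappa_1$ so small that the right side is bounded by a negative power of $T$.

\subsection{The equidistributed case}
Now suppose alternative (1) holds. Let $\tau=R^{-c_0}$, with $c_0>0$ a small absolute constant, and make a new choice $K=T^{\kappa_2}$. Let $\nu$ be the image of Lebesgue measure on $\mathcal G$ under $x\mapsto b_{x+\alpha}b_x^{-1}$. It is supported on $|g|\le K^2$.

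Fix $g_0\in G$. The pairs $(b,b')$ with $|b|,|b'|\le K$ and $|b'b^{-1}-g_0|\le\tau$ can be covered by $K^{O(1)}\tau^{-3}$ balls of radius $\tau$ for a left-invariant metric on $G\times G$. Take a smooth majorant of one such ball and sum it over $\Gamma\times\Gamma$. This gives a function $\varphi$ with $\int\varphi\ll\tau^6$ and $\mathcal S(\varphi)\ll(K/\tau)^{O(1)}$. By alternative (1),
\[
\nu\{g:|g-g_0|\le\tau\}\ll K^{O(1)}\big(\tau^3+\tau^{-O(1)}R^{-\kappa_0}\big)\ll K^{O(1)}\tau^3,
\]
provided $c_0$ is small enough.

By \eqref{eq:coset}, Lemmas \ref{lemma:regular} and \ref{lemma:local}, and Corollary \ref{coro:flat} with $\kappa=c_0\kappa_1$, we again obtain $I(\alpha)\ll K^{-1/2}+K^{O(1)}T^{-\eta}$. This time $\eta$ is independent of $\kappa_2$. Choosing $\kappa_2$ small proves Theorem \ref{thm:smooth}. \qed

\section{Unsmoothing}
Theorem \ref{thm:smooth} does not hold for all $\alpha$, so we need to remove the weight while moving $\alpha$ only slightly.

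\begin{mylemma}\label{lemma:unsmoothing}
Let $a_n=A(n)$ or $a_n=\lambda(n)^2$. Suppose $W\gg1$ and $W^{(j)}\ll_j1$ on $[1,2]$. Let $(b_n)_{n\in\mz}$ satisfy $\sum|b_n|\ll N^2$, and $b_n=a_nW(n/N)$ for $N\le n\le2N$. If $N^c\le Z\le N$ for a fixed $c>0$, then
\[
\sum_{N<n\le2N}a_ne(\alpha n)\ll Z\sup_{|\beta|\le Z^2}\Big|\sum_nb_ne\big((\alpha+\beta/N)n\big)\Big|+\frac{N(NT)^\eps}{Z^{1/2}}.
\]
\end{mylemma}
\begin{proof}
Let $g$ be smooth, supported on $[1,2]$ and equal to $1$ on $[1+1/Z,2-1/Z]$, with $g^{(j)}\ll_jZ^j$. By \eqref{eq:moments} and Cauchy--Schwarz, inserting $g(n/N)$ changes the sum by $\ll N(NT)^\eps Z^{-1/2}$. With $k=g/W$, the smoothed sum is
\[
\int_\mr\widehat k(\beta)\sum_nb_ne\big((\alpha+\beta/N)n\big)\,d\beta.
\]
Since $\widehat k(\beta)\ll_j(1+|\beta|/Z)^{-j}$, the range $|\beta|>Z^2$ is negligible and $\int|\widehat k|\ll Z$.
\end{proof}

We finish by proving Theorem \ref{thm:RS}. Let $NT^{-\delta/4}\le N'\le N$. For $|\beta|\le T^{\delta/4}$ and $1\le q\le T^{\delta/4}$,
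\[
\|q(\alpha+\beta/N')\|>(T^{3\delta/4}-T^{\delta/2})/N'>T^{\delta/4}/N'.
\]
So Theorem \ref{thm:smooth} applies with $N'$, $\alpha+\beta/N'$ and $\delta/4$ in place of $N$, $\alpha$ and $\delta$. Let $\eta$ be the resulting exponent, and take $Z=T^{\min(\delta/8,\eta/2)}$. By \eqref{eq:unfold} and Lemmas \ref{lemma:W} and \ref{lemma:unsmoothing},
\[
\sum_{N'<n\le2N'}\lambda(n)^2e(\alpha n)\ll N^{1+\eps}\big(T^{-\eta/2}+Z^{-1/2}\big).
\]
Sum this over dyadic $N'$, and use \eqref{eq:moments} for $n\le2NT^{-\delta/4}$. This proves Theorem \ref{thm:RS}, and with it Theorem \ref{thm:range}. \qed

\end{document}
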